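\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\GG{\mathbf{G}}
\newcommand\OO{\mathcal{O}}
\newcommand\LL{\mathcal{L}}
\newcommand\TT{\mathcal{T}}
\newcommand\MM{\mathcal{M}}
\newcommand\DD{\mathfrak{D}}
\DeclareMathOperator\Mat{Mat}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Nm{Nm}
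\DeclareMathOperator\Nrd{Nrd}
\DeclareMathOperator\adj{adj}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\cork{cork}

\begin{document}
\title[A converse theorem in the sum-rank metric]
{A converse theorem for Algebraic Geometry codes in the sum-rank metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that linear sum-rank metric codes with square blocks of size
$r\geq2$ which come within a constant of the Singleton bound are Algebraic
Geometry codes. Up to boundedly many blocks and a bounded codimension, every
such code of large dimension and distance is obtained by evaluating a
Riemann--Roch space of a division algebra, or of its Hermitian elements, on a
curve of bounded genus. We deduce the optimal length of these codes. For $q$
large, the largest number of blocks of a code over $\F_q$ with Singleton defect
at most $r^2g$, large dimension and relative distance bounded away from zero is
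exactly $N_q(g)-2$, where $N_q(g)$ is the largest number of rational points on
a curve of genus $g$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The sum-rank metric lies between the Hamming metric and the rank metric. An
account of its theory, and of its uses in network coding and storage, can be
found in \cite{MSK22}. This paper is about codes whose blocks are square
matrices. We write $\Mat_r(k)$ for the space of $r\times r$ matrices over a
field $k$.

\begin{definition*}
A \emph{code} with $s$ blocks of size $r$ is a nonzero $k$-linear subspace
$C\subset\Mat_r(k)^s$. We denote its dimension by $\kappa$. Its \emph{minimum
distance} $d$ is the least value of $\sum_i\rk c_i$ on the nonzero words
$(c_1,\dots,c_s)\in C$.
\end{definition*}

These parameters satisfy the Singleton bound $\kappa\leq r(rs-d+1)$, see
\cite{BGR21}.

\begin{definition*}
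The \emph{defect} of $C$ is $r(rs-d+1)-\kappa$. Codes of defect zero are said
to be \emph{maximum sum-rank distance} (MSRD).
\end{definition*}

Over $\F_q$, the linearized Reed--Solomon codes of Mart\'inez-Pe\~nas
\cite{MP18} are MSRD and have up to $q-1$ blocks. Berardini and Caruso
\cite{BC24} obtained longer codes, the \emph{linearized Algebraic Geometry
codes}, from a division algebra over the function field of a curve. The blocks
correspond to rational points of the curve, and the defect is controlled by the
genus and the ramification. Duality and decoding for these codes were developed
in \cite{BCD26}, and explicit and asymptotic constructions in \cite{BBGM26}.

\subsection*{Motivations}
Curves allow one to gain length at the cost of some defect. Two questions
follow: is this trade-off the best possible one, and is there any other way to
achieve it?

In the Hamming metric the first question is notoriously hard. For defect zero
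it is the MDS conjecture, which goes back to Segre and was proved over prime
fields by Ball \cite{Ball12}. For defect one it asks how much longer than
elliptic codes a code can be. In the sum-rank metric, bounds of size about $q$
on the number of square blocks of an MSRD code were obtained, in various ranges
of parameters, in \cite{BGR21,BC24,AZ26,MP26}. Astore and Zullo \cite{AZ26}
also propose an analogue of the MDS conjecture. For an arbitrary fixed defect
we know of no bound of the form $(1+o(1))q$ in the literature, and of no result
showing that curves of higher genus must appear.

\subsection*{Our contribution}
We answer both questions for blocks of size $r\geq2$ and bounded defect. We use
the term \emph{linearized Algebraic Geometry code} in the coordinate-free sense
of Definition~\ref{def:code}. Such a code is attached to a lattice $E$ in a
division algebra over a function field, or in the Hermitian elements of such an
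algebra. It has a designed distance $rs-N(E)$, where $N(E)$ is the degree of
the norm of $E$.

\begin{mainthm}\label{thA}
For all $r\geq2$ and $\Delta\geq0$ there is a constant $B$ with the following
property. Let $C\subset\Mat_r(\F_q)^s$ be a code of defect at most $\Delta$,
over any finite field, with $\kappa\geq B$ and $d\geq B$. After deleting at
most $B$ blocks, $C$ is a subcode of codimension at most $B$ of a linearized
Algebraic Geometry code, on a curve of genus at most $B$, with
$N(E)\leq\kappa/r+B$. In particular $s\leq q+B\sqrt q$.
\end{mainthm}

The bound on $N(E)$ means that the designed distance accounts for the true
distance of $C$, up to a constant. No structure is assumed on $C$ beyond
$\F_q$-linearity.

Let $N_q(g)$ be the largest number of rational points on a smooth projective
geometrically integral curve of genus $g$ over $\F_q$.

\begin{mainthm}\label{thB}
Let $r\geq2$, $\Delta\geq0$ and $0<\delta<1$, and put
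$g=\lfloor\Delta/r^2\rfloor$. There is a constant $B$ such that the following
holds for all sufficiently large $q$. Let $s_{\max}$ be the largest $s$ for
which $\Mat_r(\F_q)^s$ contains a code of defect at most $\Delta$ with
$\kappa\geq B$ and $d\geq\delta rs$. Then
\[N_q(g)-2\leq s_{\max}\leq N_q(g)+B.\]
If $\Delta=r^2g$, then $s_{\max}=N_q(g)-2$.
\end{mainthm}

For $g=0$ this gives the bound $s\leq q-1$ for MSRD codes. For general $g$ it
identifies an extremal problem on spaces of matrices with the problem of
finding curves with many points.

\begin{remark*}
Some lower bounds on $\kappa$ and $d$ are needed: there are MSRD codes of every
length with $\kappa=r$ (repetition codes) and with $d=2$ (parity-check codes).
Subcodes and extra blocks must be allowed in Theorem~\ref{thA}, since they
change the defect by a bounded amount. The theorem is false for $r=1$, because
a general code over a large field is MDS. Our constants come from a compactness
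argument and are not explicit.
\end{remark*}

The curve is found as follows. The determinant of a block is a form of degree
$r$ on $C$. When the defect is small, any $\kappa/r+O(1)$ of these forms have
no common nonzero rational solution, although they cut out a variety of large
dimension. By the Lang--Weil theorem this variety is geometrically reducible.
We show that this can happen for a general choice of blocks only if the forms
lie on a curve of degree $\kappa/r+O(1)$.

\subsection*{Organisation of the paper}
Section~\ref{sec:twisted} collects what we need on determinants and division
algebras, and constructs the codes that attain the bound of Theorem~\ref{thB}.
Section~\ref{sec:families} contains the main geometric argument. We prove
Theorem~\ref{thA} in Section~\ref{sec:converse} and Theorem~\ref{thB} in
Section~\ref{sec:length}. Section~\ref{sec:conclusion} discusses related work
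and open problems.

\section{Codes from twisted determinants}\label{sec:twisted}

From now on $r\geq2$ and $\Delta\geq0$ are fixed. Unless we say otherwise, the
words \emph{constant} and \emph{bounded} and the symbol $O(1)$ refer to
quantities depending only on $r$ and $\Delta$.

\subsection{Minors}
We view a code as a vector space $C$ with linear maps $M_i:C\to\Mat_r(k)$,
called its \emph{blocks}. Put $D(\kappa)=\lfloor(\kappa+\Delta)/r\rfloor-1$ and
$\cork=r-\rk$. The defect is at most $\Delta$ if and only if
\begin{equation}\label{eq:cork}
\sum_i\cork M_i(c)\leq D(\kappa)\qquad\text{for all nonzero }c\in C.
\end{equation}
This condition also makes sense for infinitely many blocks.

Given subspaces $U_i\subset k^r$, for $i$ in a finite set $J$, we put
\[C_U=\{c\in C\mid M_i(c)U_i=0\text{ for all }i\in J\}.\]
We call $C_U$ a \emph{minor} of \emph{weight} $j=\sum_i\dim U_i$. Its dimension
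is at least $\kappa-rj$, and its nonzero words have total corank at most
$D(\kappa)-j$ outside $J$. Hence $C_U$, with the blocks outside $J$, again
satisfies \eqref{eq:cork}. We say that the blocks in $J$ are \emph{independent}
if $C\to\Mat_r(k)^J$ is surjective.

\begin{lemma}\label{lem:indep}
Assume \eqref{eq:cork} and $rs>D(\kappa)$; the latter holds if $d>\Delta$. Then
every set $J$ of at most $\kappa/r^2$ blocks contains at least $|J|-\Delta$
independent blocks.
\end{lemma}

\begin{proof}
Take $U_i=k^r$ for $i\in J$, and choose subspaces at other blocks so that the
weight is $D(\kappa)+1$. This minor is zero. So the common kernel of the blocks
in $J$ has dimension at most $r(D(\kappa)+1-r|J|)\leq\kappa+\Delta-r^2|J|$.
If we impose the vanishing of these blocks one after the other, all but at most
$\Delta$ of them lower the dimension by $r^2$. Those are independent.
\end{proof}

\subsection{The determinant}
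We use the following theorem of Frobenius, in the form given by Waterhouse
\cite{Wat87}.

\begin{theorem}\label{th:frob}
Over any field, the group scheme $\GG$ of linear automorphisms of $\Mat_r$ that
preserve $\det$ up to a scalar is smooth and has two components. The identity
component $\GG^\circ$ consists of the maps $x\mapsto PxQ$, and the other one
contains the transposition.
\end{theorem}

The \emph{radical} of a form $f$ on $C$ is the subspace of those $x\in C$ for
which the derivative $\partial_xf$ is the zero polynomial. Since
$\partial_x\det(y)=\tr(\adj(y)x)$, the radical of $\det M$ is $\ker M$ whenever
$M:C\to\Mat_r$ is surjective. The classes $[\det M]$ of these forms make up one
$\mathrm{GL}(C)$-orbit $\DD\subset\PP(\Sym^rC^*)$. By Theorem~\ref{th:frob} the
surjective maps form a $\GG$-torsor over $\DD$, so $M\mapsto[\det M]$ is
smooth. In particular, every tangent vector at $\det M$ to the cone over $\DD$
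is a form
\begin{equation}\label{eq:tangent}
c\longmapsto\tr\big(\adj(M(c))\,M'(c)\big),\qquad M'\in\Hom(C,\Mat_r).
\end{equation}

\begin{lemma}\label{lem:dets}
Let $M_1,\dots,M_m$ be independent blocks over an algebraically closed field.
The variety $Z$ defined by $\det M_1=\dots=\det M_m=0$ is integral. The only
points of the closure $\overline\DD$ that vanish on $Z$ are the $[\det M_i]$.
\end{lemma}

\begin{proof}
The scheme $Z$ is a product of integral hypersurfaces and of an affine space.
So it is integral, and a form of degree $r$ vanishing on it is a linear
combination of the $\det M_i$. If two coefficients are nonzero, the radical of
this combination has codimension at least $2r^2$; here we use $r\geq2$. On
$\overline\DD$ the radical has codimension at most $r^2$.
\end{proof}

A \emph{twisted determinant} over a field $K$ is a vector space $V$ with a form
$\Nm$ that becomes isomorphic to $(\Mat_r,\det)$ over $\overline K$. We
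consider $\Nm$ up to a scalar, so we may choose $e_1\in V$ with $\Nm(e_1)=1$.
The isomorphisms that send $e_1$ to the identity matrix form a torsor under
$\mathrm{PGL}_r\rtimes\Z/2\Z$. This leaves two cases.
\begin{itemize}
\item In the \emph{inner} case, $V$ is a central simple algebra of degree $r$
and $\Nm$ is its reduced norm $\Nrd$. We put $K'=K$.
\item In the \emph{unitary} case, there is a separable quadratic extension
$K'/K$ such that $V\otimes K'$ is a central simple algebra with reduced norm
$\Nm$. The conjugation of $K'/K$ acts on it as an anti-automorphism
$z\mapsto z^*$, whose fixed space is $V$.
\end{itemize}
The form $\Nm$ is anisotropic if and only if $V\otimes K'$ is a division
algebra. Indeed, in the unitary case a nonzero zero divisor $z$ gives the
vectors $zez^*\in V$ of norm zero, and one of them is nonzero as $e$ runs
through a basis of $V$.

\subsection{The code construction}
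Let $X$ be a smooth projective geometrically integral curve over $\F_q$, of
genus $g_X$ and with function field $K$. Let $(V,\Nm)$ be a twisted determinant
over $K$. A \emph{lattice} is a coherent $\OO_X$-submodule $E\subset V$ that
spans $V$. It is a vector bundle of rank $r^2$. The coefficients of $\Nm$ in
local bases of $E$ generate an invertible sheaf $\LL(E)\subset K$, and we put
\[N(E)=\deg\LL(E).\]
A rational point $p$ is \emph{regular} for $E$ if the form induced on the fibre
of $E$ at $p$ is isomorphic over $\F_q$ to a nonzero multiple of $\det$. We
then identify this fibre with $\Mat_r(\F_q)$. Since $M\mapsto[\det M]$ is
smooth, the identification lifts to the completed local ring. Consequently $p$
splits in $K'$, the algebra is unramified there, and the norm of a section
vanishes at $p$ to order at least the corank of its value.

\begin{definition}\label{def:code}
Assume that $\Nm$ is anisotropic, and let $p_1,\dots,p_s$ be distinct regular
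points for $E$. The associated \emph{linearized Algebraic Geometry code} is the
image of the evaluation map $H^0(E)\to\Mat_r(\F_q)^s$.
\end{definition}

Counting the zeros of the norm gives $d\geq rs-N(E)$. This is the argument of
\cite{BC24}, where $V$ is a quotient of a ring of Ore polynomials and $E$ is an
explicit lattice in it.

We take from \cite{Rei75} the standard facts on a central simple algebra of
degree $r$ over $K$. Its local invariants add up to zero. Their orders $m_x$
are the local indices, and the algebra is a division algebra if and only if the
least common multiple of the $m_x$ is $r$. Every finite family of invariants in
$\frac1r\Z/\Z$ with sum zero occurs. Every maximal order has degree $-\rho$,
where
\[\rho=\frac{r^2}2\sum_x\Big(1-\frac1{m_x}\Big)\deg x .\]

\begin{lemma}\label{lem:degree}
Every lattice satisfies $\deg E\leq rN(E)$. If $V$ is a division algebra, then
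\begin{equation}\label{eq:chi}
\chi(E)\leq r\big(N(E)+1\big)-r^2g_X .
\end{equation}
Equality in \eqref{eq:chi} implies that exactly two places ramify, both
rational and of index $r$.
\end{lemma}

\begin{proof}
We first show that $\deg E\leq rN(E)-\rho$ in the inner case. The first
assertion follows after base change to $K'$.

Complete at a place $x$ and write $V_x=\Mat_n(Q)$, where $Q$ is a division
algebra of degree $m=m_x$. Let $e$ be the valuation of a generator of $\LL(E)$
at $x$. Give the position $(i,j)$ the weight $ni+j$, and call \emph{leading
entry} of a matrix its nonzero entry of largest weight. Let $e_{ij}$ be the
least valuation of $\Nrd(y)$, where $y$ is the leading entry, in position
$(i,j)$, of an element of $E_x$.

Let $\pi$ be a permutation, and let $z_i\in E_x$ have leading entry $y_i$ in
position $(i,\pi(i))$. The reduced norm is homogeneous for the weights. Hence
only leading entries contribute to the coefficient of $\prod_i\tau_i^m$ in
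$\Nrd(\sum_i\tau_iz_i)$, which equals $\pm\prod_i\Nrd(y_i)$. Thus
$\sum_ie_{i\pi(i)}\geq e$. Summing over the $n$ cyclic shifts gives
$\sum_{i,j}e_{ij}\geq ne$.

The residue field of the maximal order $\OO_Q$ has length $m$. Filtering by
weight, we see that the colength of $E_x$ in $\Mat_n(\OO_Q)$, counted with its
sign, is at least $m\sum e_{ij}\geq re$. All maximal orders of $V_x$ have the
same volume. Summing over $x$ therefore gives $\deg E\leq rN(E)-\rho$.

Now let $V$ be a division algebra. At least two places ramify. If exactly two
do, both have index $r$, so $\rho\geq r(r-1)$, with equality only if both are
rational. If more than two do, then $\sum_x(1-1/m_x)\geq2$ and $\rho\geq r^2$.
This is clear for four places or more. For three places, the only possible
exceptions are the triples of indices $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ and
$(2,3,5)$, and for these the invariants cannot add up to zero. We conclude with
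$\chi(E)=\deg E+r^2(1-g_X)$.
\end{proof}

\begin{proposition}\label{prop:construction}
Let $s=\#X(\F_q)-2$ and $rg_X\leq N<rs$. There is a code in $\Mat_r(\F_q)^s$
with $\kappa\geq r(N+1)-r^2g_X$ and $d\geq rs-N$. Its defect is at most
$r^2g_X$.
\end{proposition}

\begin{proof}
Let $V$ have invariants $1/r$ and $-1/r$ at two rational points and be
unramified elsewhere. Take a maximal order and, at the first point, replace it
by the $(-N)$-th power of its radical. The resulting lattice has $N(E)=N$ and
$\deg E=rN-r(r-1)$, and the $s$ other rational points are regular. Evaluation
is injective because $N<rs$. Hence $\kappa\geq\chi(E)=r(N+1)-r^2g_X$.
\end{proof}

\subsection{Zeros of bounded height}
The \emph{height} of a function is the degree of its divisor of poles. In the
next lemma, ``bounded'' means bounded in terms of $r$ and $h$.

\begin{lemma}\label{lem:small}
Assume that $g_X\leq h$, and that $V$ has a basis $e_1,\dots,e_{r^2}$ with
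$\Nm(e_1)=1$ in which the coefficients of $\Nm$ have height at most $h$. Then
$K'$ has bounded genus. If $\Nm$ is isotropic, it has a nonzero isotropic
vector whose coordinates have bounded height.
\end{lemma}

\begin{proof}
By Theorem~\ref{th:frob}, $V\otimes\overline K$ has exactly two structures of
matrix algebra with unit $e_1$ and determinant $\Nm$. By elimination of
quantifiers, their structure constants are roots of nonzero polynomials of
bounded degree whose coefficients have bounded height. So they have bounded
height. They generate $K'$, which is therefore the function field of a curve of
bounded bidegree in $X\times\PP^1$. This bounds its genus.

We now work on the curve of $K'$. Let $G$ be an effective divisor of bounded
degree that dominates the poles of the structure constants. Then
$\OO e_1+\sum_i\OO(-G)e_i$ is an order. It lies in a maximal order
$\mathcal R$, with bounded colength since $\deg\mathcal R\leq0$. In particular
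$\deg\mathcal R$ is bounded.

If $\Nm$ is isotropic, then $V\otimes K'=\Mat_n(Q)$ with $Q$ a division algebra
and $n\geq2$. Write $\mathcal R=\End_{\OO_Q}(\MM)$, where $\OO_Q$ is a maximal
order of $Q$ and $\MM$ is a locally free $\OO_Q$-module of rank $n$
\cite[\S18, \S21]{Rei75}. With $\MM^\vee=\Hom_{\OO_Q}(\MM,\OO_Q)$ we have
\[\deg\MM+\deg\MM^\vee=2n\deg\OO_Q=\tfrac2n\deg\mathcal R.\]
By Riemann--Roch there are divisors $G_1$ and $G_2$, whose sum is effective of
bounded degree, such that $\MM(G_1)$ and $\MM^\vee(G_2)$ have nonzero sections
$u$ and $v$. Then $z=u\otimes v\in H^0(\mathcal R(G_1+G_2))$ is a nonzero zero
divisor of bounded height. In the unitary case we replace it by a nonzero
$ze_iz^*$.
\end{proof}

\section{Families of blocks}\label{sec:families}

In this section $\Omega$ is an algebraically closed field of any
characteristic, and $C$ is an $\Omega$-vector space of dimension $\kappa$. A
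\emph{general} choice is one made in a dense open set. A \emph{generic} choice
is the generic point, with values in an algebraically closed extension of
$\Omega$.

\subsection{Admissible families}

\begin{definition}
An irreducible closed subvariety $\TT\subset\Hom(C,\Mat_r)$ is an
\emph{admissible family} if, for all $a_1,\dots,a_m\in\{1,\dots,r\}$ with sum
$D(\kappa)+1$, there are $M_i\in\TT$ and subspaces $U_i$ of dimension $a_i$
such that $C_U=0$.
\end{definition}

The condition $C_U=0$ is open. So the restriction of an admissible family to a
general minor is admissible. We use the following notation.
\begin{itemize}
\item $L(C)\subset\Sym^rC^*$ is the span of the forms $\det M$ for $M\in\TT$,
and $\lambda(C)=\dim L(C)$.
\item $X(C)\subset\PP(L(C))$ is the closure of the set of their classes, and
$K(C)\subset\Omega(\TT)$ is its function field.
\item $\varphi:C\to L(C)^*$ is the evaluation map, $n(C)$ is the dimension of
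its image, and $C^\circ$ is the open set where $\varphi\neq0$.
\end{itemize}
For a subspace of $C$ the same symbols refer to the restricted family. Put
$\kappa_*=r^2(\Delta+r^2)$.

\begin{lemma}\label{lem:general}
Let $\TT$ be admissible.
\begin{enumerate}[(i)]
\item If $\kappa\geq\kappa_*+r^2(m-1)$, then $m$ general blocks are independent.
\item If $\kappa-rj\geq\kappa_*$, a general minor of weight $j$ has dimension
$\kappa-rj$.
\item We have $\lambda(C)\geq(\kappa-\kappa_*)/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The common kernel of $\lceil(D(\kappa)+1)/r\rceil$ general blocks is zero. If
no block is surjective, this gives
$\kappa\leq(r^2-1)\big((\kappa+\Delta)/r^2+1\big)$, whence $\kappa<\kappa_*$.
Applying this to successive general minors proves (i) and (ii). For (iii), pass
to general minors of weight one as long as the dimension is at least
$\kappa_*$. Each step lowers the dimension by $r$ and kills a nonzero form.
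\end{proof}

\begin{lemma}\label{lem:field}
Let $C'\subset C$ be a subspace on which $m\geq1$ general blocks are
independent. If $K(C')\neq K(C)$, then $\lambda(C)\geq\lambda(C')+m$.
\end{lemma}

\begin{proof}
Let $F=\Omega(\TT)$ and let $M:C\to\Mat_r(F)$ be the generic block. Multiplying
it by an invertible matrix, we may assume that $M(C')$ contains the identity.
Then the elements $\det M(c)$, for $c\in C$, span a space of dimension
$\lambda(C)$ and generate the field $K(C)$. The same holds for $C'$.

On $C'$ the form $\det M$ has coefficients in $F'=K(C')$, so its radical is
defined over $F'$. Hence the $F'$-span $V'$ of $M(C')$ satisfies
$V'\otimes_{F'}F=\Mat_r(F)$, and $\det$ is defined over $F'$ on $V'$. As
$K(C)\neq F'$, some $w\in M(C)$ lies outside $V'$. Choose an $F'$-linear map
$\pi:F\to F'$ with $\pi(1)=0$ and $w'=(1\otimes\pi)(w)\neq0$.

For $c\in C'$, the element $\tr(\adj(M(c))w)$ is a coefficient of
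$\det(M(c)+\tau w)$, so it lies in the span of $\det M(C)$. Its image under
$\pi$ is $\tr(\adj(M(c))w')$. These images span a space of dimension at least
$m$. Indeed, at $m$ general points of $\TT$ we can make any one of the $m$
values nonzero and the others zero. Since $\pi$ kills the span of $\det M(C')$,
the lemma follows.
\end{proof}

\begin{lemma}\label{lem:surface}
If $\TT$ is admissible and $\dim X(C)\geq2$, then
\[\lambda(C)\geq\frac\kappa r+\frac\kappa{4r^2}-O(1).\]
\end{lemma}

\begin{proof}
We may assume that $\kappa$ is large. Let $j=\lfloor\kappa/4r\rfloor$ and form
a chain $C=C_0\supset\dots\supset C_j$, where each step imposes $M(c)U=0$ for a
general block $M$ and a general plane $U$. By Lemma~\ref{lem:general} we have
$\dim C_j=\kappa-2rj$ and $\lambda(C_j)\geq(\kappa-\kappa_*)/r-2j$.

Suppose that $\dim X(C_i)\geq2$. The tangent space at $\det M$ to the cone over
$X(C_i)$ is a subspace of $L(C_i)$ of dimension at least three. By
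\eqref{eq:tangent} it vanishes on $C_{i+1}$. So
$\lambda(C_i)\geq\lambda(C_{i+1})+3$.

If all the fields $K(C_i)$ agree, we get $\lambda(C)\geq(\kappa-\kappa_*)/r+j$.
Otherwise consider the first $i$ with $K(C_{i+1})\neq K(C_i)$. The earlier
steps lower $\lambda$ by at least three each. Since $\dim C_{i+1}\geq\kappa/2$,
Lemma~\ref{lem:field} shows that this step lowers it by at least
$\kappa/2r^2-O(1)$. We conclude by applying Lemma~\ref{lem:general}(iii) to
$C_{i+1}$.
\end{proof}

\subsection{Monodromy}
Assume in this subsection that $X=X(C)$ is a curve, of degree $N$. Its points
are forms on $C$, up to scalars. The \emph{zeros} of $c\in C^\circ$ are the
finitely many $p\in X$ with $p(c)=0$.

A form determines its block only up to transposition, and we must keep track of
this. The quotient of the space of surjective blocks by $\GG^\circ$ is a double
cover of $\DD$. Let $\widehat X$ be the closure of the image of $\TT$ in it.
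This is an irreducible curve of degree one or two over $X$. A point of
$\widehat X$ above a zero is called an \emph{oriented zero}. A point of
$\widehat X$ determines a block $M$ up to $\GG^\circ$. It therefore determines
the family of \emph{kernel subspaces} $\{c\mid M(c)u=0\}$, for
$u\in\PP^{r-1}$. If $M(c)$ has corank one, exactly one of them contains $c$.

\begin{lemma}\label{lem:monodromy}
Assume that nine general blocks are independent, and let $c$ be the generic
point of $C$. Then $c$ has $N$ simple zeros. The group
$\mathrm{Aut}(\overline{\Omega(c)}/\Omega(c))$ induces on them a group that
contains the alternating group $A_N$. For $m\leq N-2$, it acts transitively on
the $m$-tuples of oriented zeros lying above distinct zeros.
\end{lemma}

\begin{proof}
We have $N\geq\lambda(C)-1\geq8$. Let $p_1,\dots,p_m$ be distinct zeros, with
$m\leq6$. We claim that they are independent generic points of $X$, and that
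$c$ is the generic point of the variety $Z_m$ defined by $p_1=\dots=p_m=0$.

Assume this for $m-1$. If $p_m$ were algebraic over
$\Omega(p_1,\dots,p_{m-1})$, it would vanish on $Z_{m-1}$, contrary to
Lemma~\ref{lem:dets}. So the $p_i$ are independent. They are algebraic over
$\Omega(c)$, so $c$ has transcendence degree $\kappa-m$ over them. As $Z_m$ is
geometrically integral of that dimension, the claim follows.

If the hyperplane defined by $c$ were tangent to $X$ at $p_1$, a form of degree
$r$ not proportional to $p_1$ would vanish on $Z_1$. So the zeros are simple.
The claim also gives transitivity on oriented $m$-tuples for $m\leq6$. By the
classification of finite simple groups, a $6$-transitive permutation group
contains the alternating group \cite{Cam81}.

It remains to treat orientations when $\widehat X\to X$ has degree two. The
permutations of the oriented zeros that come from automorphisms and fix every
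zero form an $A_N$-stable subspace $W$ of $\F_2^N$. Either $W$ contains all
vectors of even weight, and we are done, or $|W|\leq2$. In the second case, the
stabilizer of three zeros in the permutation group of the oriented zeros has
order at most $4|A_{N-3}|$, and has the simple group $A_{N-3}$ as a composition
factor. So it has no quotient $(\Z/2\Z)^3$. This contradicts transitivity on
oriented triples.
\end{proof}

\subsection{Reducible intersections}
The next proposition is the heart of the paper.

\begin{proposition}\label{prop:curve}
There are constants $\kappa_0$ and $b$ with the following property. Let $\TT$
be admissible, with $\kappa\geq\kappa_0$, and put $D=D(\kappa)$. Assume that,
for general $M_1,\dots,M_{D+1}\in\TT$, the set
\begin{equation}\label{eq:Z}
\{c\in C^\circ\mid\det M_1(c)=\dots=\det M_{D+1}(c)=0\}
\end{equation}
is empty or reducible. Then $X(C)$ is a curve of degree at most $\kappa/r+b$.
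\end{proposition}

\begin{proof}
A constant $\kappa_1$ will be chosen in Step~3. We take $\kappa_0$ and $b$
large in terms of it.

By Lemma~\ref{lem:general}, $X=X(C)$ is not a point. It is enough to prove the
degree bound for curves. Indeed, any finite subset of $\TT$ lies on an
irreducible curve $\TT'\subset\TT$. We can choose this subset so that $\TT'$ is
admissible, has the same space $L(C)$, and satisfies the hypothesis on
\eqref{eq:Z}. If $\dim X\geq2$, we can also include arbitrarily many blocks
whose determinants are distinct points of a proper hyperplane section of $X$.
The curve of determinants of $\TT'$ then has arbitrarily large degree, contrary
to the bound.

So let $X$ be a curve of degree $N$, and assume for a contradiction that
$N>\kappa/r+b$. We call an integer $m$ \emph{relevant} if
$\kappa_*+3r^2\leq\kappa-rm\leq\kappa_1$.

\smallskip
\emph{Step 1: generic minors.}
Let $m$ be relevant. Take $m$ independent generic points of $\widehat X$, above
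$p_1,\dots,p_m$, and a generic kernel subspace $\Lambda_i$ at each of them.
These data generate an algebraically closed field $\Omega_m$ of transcendence
degree $rm$ over $\Omega$. The minor $C_m=\bigcap_i\Lambda_i$ has dimension
$\kappa-rm$. Let $c$ be its generic point over $\Omega_m$.

By Lemma~\ref{lem:general}, the $i$-th block is surjective on the intersection
of the other kernel subspaces, so it has corank one at $c$. By the same lemma
$c\in C^\circ$. Hence all the data are algebraic over $\Omega(c)$, and $c$ is a
generic point of $C$ over $\Omega$. By Lemma~\ref{lem:monodromy}, any $m$
oriented zeros of $c$ above distinct zeros, with the kernel subspaces that
contain $c$, can play the same role.

\smallskip
\emph{Step 2: we have $n(C_m)\leq D-m+2$ for every relevant $m$.}
Suppose not, and put $j=D-m+2$. The zeros of $c$ determine $\varphi(c)$ up to a
scalar, so they have transcendence degree $n(C_m)-1\geq j$ over $\Omega_m$.
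Thus $j$ of them are independent over $\Omega_m$. By
Lemma~\ref{lem:monodromy}, we obtain:
\begin{itemize}
\item[$(\star)$] any $D+2$ oriented zeros of a generic point of $C$, above
distinct zeros, together with the kernel subspaces containing this point at the
first $m$ of them, are generic.
\end{itemize}

For a set $I$ of at most $D+2$ zeros of $c$, put $k_I=\Omega(I)$ and
$K_I=\Omega(c,I)$, and let $\ell_I$ be the separable closure of $k_I$ in $K_I$.
Let $Z_I\subset C^\circ$ be the common zero set of the forms in $I$. The
generic point of a geometric component of $Z_I$ has transcendence degree at
least $\kappa-|I|$ over $k_I$, and $I$ is algebraic over it. So it is a generic
point of $C$. By Lemma~\ref{lem:monodromy}, $Z_I$ is irreducible over $k_I$,
with function field $K_I$. Its number of geometric components
\[\nu_{|I|}=[\ell_I:k_I]\]
depends only on $|I|$. For $I\subset J$ the extension $k_J/k_I$ is regular, so
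these numbers do not decrease with $|I|$.

We first bound them. Let $I=\{p_1,\dots,p_{D+2}\}$. By $(\star)$, every
geometric component of $Z_I$ has a generic point over $\overline{k_I}$ that
lies in $C_m$. This point has transcendence degree $\dim C_m-j$ over
$\Omega_m(I)$. The intersection of $C_m\cap C^\circ$ with the $j$ generic
hypersurfaces $p_{m+1}=\dots=p_{D+2}=0$ has that same dimension, so the point
is generic in one of its components. Distinct components of $Z_I$ give distinct
components of this intersection. B\'ezout's theorem yields
\[\nu_{D+2}\leq r^j\leq R,\qquad\text{where }R=r^{\kappa_1+\Delta+2}.\]
The essential point is that $R$ does not depend on $\kappa$.

By hypothesis $\nu_{D+1}>1$. Let $l\leq D$ be minimal with $\nu_{l+1}>1$. By
Lemmas~\ref{lem:dets} and~\ref{lem:general} we have $l\geq\kappa/r^2-O(1)$. So
we may assume that $l>2^R$, and also that $N-l>R+4$.

Let $|I|=l$ and let $p\notin I$ be another zero. We claim that
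$\ell_{I\cup p}/k_I$ is a regular extension. It is separable, so we need only
show that $k_I$ is separably closed in $K_{I\cup p}$. Let $F$ be the separable
closure of $k_I$ in the field generated by $c$ and all its zeros. The pointwise
stabilizer $\Gamma_I$ of $I$ in the Galois group of the zeros is alternating or
symmetric of degree $N-l$. It acts on $F$ with fixed field $\ell_I=k_I$. If
this action were faithful, $F\cap K_{I\cup p}$ would have degree $N-l$ over
$k_I$, and we would get $\nu_{l+1}\geq N-l>R$. So the kernel of the action
contains the alternating group, and is transitive on the zeros outside $I$.
Then $\Gamma_{I\cup p}$ and $\Gamma_I$ have the same fixed field in $F$. This
proves the claim.

Now let $|J|=l+2$, let $p\neq p'$ be in $J$, and put $I=J\setminus\{p,p'\}$.
The regular extensions $\ell_{I\cup p}$ and $\ell_{I\cup p'}$ of $k_I$ are
algebraically independent, hence linearly disjoint. So their compositum has
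degree $\nu_{l+1}^2>\nu_{l+1}$ over $k_J$. It follows that the $l+2$ fields
$\ell_{J\setminus p}\,k_J$, for $p\in J$, are distinct. They are intermediate
fields of $\ell_J/k_J$, a separable extension of degree at most $R$, which has
at most $2^R$ of them. This contradiction completes Step~2.

\smallskip
\emph{Step 3: some $X(C_m)$ has degree bounded in terms of $\kappa_1$.}
We view $C_{m+1}$ as a generic minor of $C_m$. It lies in the integral
hypersurface $H\subset C_m$ defined by $p_{m+1}$. The set $\varphi(H)$ lies in
a hyperplane that does not contain $\varphi(C_m)$. Hence
\[n(C_{m+1})\leq\dim\varphi(H)\leq n(C_m)-1.\]
Call the step from $m$ to $m+1$ \emph{tight} if $n(C_{m+1})=n(C_m)-1$. In a
tight step $\varphi(C_{m+1})$ is dense in $\varphi(H)$. A form in $L(C_m)$ that
vanishes on $C_{m+1}$ then vanishes on $H$, and so is a multiple of $p_{m+1}$.
Thus $\lambda(C_m)=\lambda(C_{m+1})+1$.

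There are $\kappa_1/r-O(1)$ relevant integers, and $n(C_m)\leq\kappa_1/r+O(1)$
for all of them by Step~2. So the number of steps that are not tight is at most
a constant $e$, which is independent of $\kappa_1$. Choose constants
$t_0=\kappa_*+3r^2<t_1<\dots<t_{e+1}$, each large in terms of the previous one,
and put $\kappa_1=t_{e+1}$. For some $i$, all steps between minors of dimension
in $[t_i,t_{i+1}]$ are tight. The smallest of these minors has
$\lambda\leq(t_i+r)^r$. So the largest one, which we now call $C_m$, satisfies
\[\lambda(C_m)\leq\tfrac1r\dim C_m+(t_i+r)^r,\qquad\dim C_m>t_{i+1}-r.\]
This is below the bound of Lemma~\ref{lem:surface}.

Let $\TT^*$ be an irreducible component of the variety
$\{M\in\Hom(C_m,\Mat_r)\mid\det M\in L(C_m)\}$ that contains the restriction of
$\TT$. It is admissible and has the same span of determinants. By
Lemma~\ref{lem:surface} its determinants form a curve, which must be $X(C_m)$.
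Now $\TT^*$ is a component of a variety defined by equations of degree $r$ in
at most $r^2\kappa_1$ variables. B\'ezout's theorem gives
$\deg X(C_m)\leq r^{r^2\kappa_1+1}$.

\smallskip
\emph{Step 4: conclusion.}
Three general blocks are independent on $C_m$, so $n(C_m)\geq3$. Hence two of
the zeros $p_{m+1},\dots,p_N$ of $c$ are independent over $\Omega_m$. By
Lemma~\ref{lem:monodromy}, any two of them are. Their restrictions to $C_m$ are
therefore $N-m$ distinct points of $X(C_m)$. They lie on the hyperplane defined
by $c$, which does not contain $X(C_m)$. So
$N\leq m+\deg X(C_m)\leq\kappa/r+b$, a contradiction.
\end{proof}

\section{The converse theorem}\label{sec:converse}

We first find the curve for codes of fixed dimension with many blocks. We then
glue the curves attached to the shortenings of an arbitrary code.

\subsection{Codes of fixed dimension}
It is important in the following statement that $b$ does not depend on
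$\kappa$.

\begin{proposition}\label{prop:fixed}
There are constants $\kappa_0$ and $b$, and for each $\kappa\geq\kappa_0$ an
integer $s(\kappa)$, with the following property. Let $C$ be a code over $\F_q$
of dimension $\kappa$ and defect at most $\Delta$, with at least $s(\kappa)$
blocks. There are a smooth projective geometrically integral curve $X_C$ over
$\F_q$ and a morphism $\psi_C:X_C\to\overline\DD\subset\PP(\Sym^rC^*)$,
birational onto its image, such that:
\begin{enumerate}[(i)]
\item the image has degree at most $\kappa/r+b$;
\item all but at most $b$ blocks $M_i$ are surjective and satisfy
$[\det M_i]\in\psi_C(X_C(\F_q))$;
\item if the kernel $C'$ of a surjective block has dimension at least
$\kappa_0$, then $X_{C'}$ can be identified with $X_C$ so that $\psi_{C'}$ is
obtained from $\psi_C$ by restricting forms.
\end{enumerate}
\end{proposition}

\begin{proof}
We enlarge the constants of Proposition~\ref{prop:curve} as we go. We first
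show that, for $s$ large, all but $O(1)$ blocks are surjective and have their
determinant on one geometrically integral curve in $\overline\DD$ of degree at
most $\kappa/r+O(1)$.

Fix $\kappa$, suppose that there are counterexamples with $s\to\infty$, and
take their ultraproduct. By \eqref{eq:cork} a linear map occurs at most
$D(\kappa)$ times as a block, so $q\to\infty$. We obtain a space $C$ of
dimension $\kappa$ over a field $k$, with infinitely many distinct blocks
satisfying \eqref{eq:cork}. The field $k$ is perfect, and every geometrically
irreducible variety over $k$ has a rational point \cite{LW54,Ax68}. The degree
and the geometric integrality of a curve are definable conditions on the
coefficients of its equations. By \L o\'s's theorem it suffices to find the
curve over $k$.

Let $\TT$ be a component of positive dimension of the Zariski closure of the
set of blocks over $\overline k$. The blocks lying in $\TT$ are dense in it, so
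$\TT$ is defined over $k$. It is admissible by \eqref{eq:cork}. If the set
\eqref{eq:Z} were irreducible for general members of $\TT$, it would be so for
some $D+1$ distinct blocks of $C$. It would then have a rational point,
contrary to \eqref{eq:cork}. By Proposition~\ref{prop:curve}, $X=X(C)$ is a
curve, and
\begin{equation}\label{eq:lambda}
(\kappa-\kappa_*)/r\leq\lambda(C)\leq\deg X+1\leq\kappa/r+O(1).
\end{equation}

Let $j$ be a large constant, and take $\kappa_0$ large in terms of $j$. Suppose
that at least $j+\Delta$ blocks are not surjective or have their determinant
outside $X$. By Lemma~\ref{lem:indep}, $j$ of them are independent, say
$M_1,\dots,M_j$. Only finitely many points of $X$ vanish on their common
kernel, by Lemma~\ref{lem:general}. By Lemma~\ref{lem:dets}, none of these
points vanishes on the whole variety $\det M_1=\dots=\det M_j=0$. So, for
general $u_1,\dots,u_j\in k^r$, no point of $X$ vanishes on the minor $C'$
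defined by $M_i(c)u_i=0$.

The linear projection $X\to X(C')$ thus has no base point. It is birational by
Lemma~\ref{lem:field}, because $\lambda(C)-\lambda(C')\leq j+O(1)$. So it
preserves the degree. But \eqref{eq:lambda} also applies to $C'$, and gives
$\deg X(C')\leq\deg X-j+O(1)$. This is a contradiction for large $j$, and our
first assertion is proved.

We return to $\F_q$ and let $X_C$ be the normalization of the curve just found.
The surjective blocks with determinant on this curve form at most two
irreducible families. One of them contains about half of the blocks of $C$ or
more, so it is admissible, and \eqref{eq:lambda} holds for it.

Write $N$ for the degree of the curve. Suppose that $e<\lambda(C)$ of its
points have several geometric preimages in $X_C$. The hyperplanes through them
give at least $\lambda(C)-e$ independent sections of a line bundle of degree at
most $N-2e$. So $e\leq N+1-\lambda(C)=O(1)$. A rational point with a single
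preimage lifts to a rational point, and (ii) follows.

In (iii), the projection of the curve of $C$ is a curve of degree at most $N$.
It shares with the curve of $C'$ the determinants of all but $O(1)$ blocks, and
by \eqref{eq:cork} each determinant comes from at most $D(\kappa)$ blocks. For
$s$ large the two curves therefore coincide. Finally
$\lambda(C)-\lambda(C')=O(1)$, so the projection is birational by
Lemma~\ref{lem:field}.
\end{proof}

\subsection{Proof of Theorem~\ref{thA}}
Let $C$ have defect at most $\Delta$, with $\kappa$ and $d$ large. Using
Lemma~\ref{lem:indep} repeatedly, we choose a set $S$ of independent blocks
whose common kernel has dimension between $\kappa_0$ and $\kappa_0+r^2$. The
set $T$ of the other blocks has at least $d/r$ elements. For $A\subset S$, let
$C_A$ be the space of words that vanish on $S\setminus A$. It is a code of
defect at most $\Delta$ with blocks $T\cup A$, and
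$\dim C_A=\dim C_\emptyset+r^2|A|$.

We call $A$ \emph{small} if its size is at most a large constant. We take $d$
so large that Proposition~\ref{prop:fixed} applies to $C_A$ for every small
$A$. None of the bounds below depends on the meaning of ``small''.

\smallskip
\emph{Step 1: the curve and the form.}
By Proposition~\ref{prop:fixed}(iii), the codes $C_A$ with $A$ small share the
same curve $X$. Its genus is bounded, since the image of $\psi_{C_\emptyset}$
has bounded degree. Let $K$ be its function field. Fix a nonzero
$c_0\in C_\emptyset$. It is invertible in most blocks, so we can represent the
generic value of $\psi_{C_A}$ by a form $f_A$ on $C_A\otimes K$ with
$f_A(c_0)=1$. These forms are compatible with restriction.

The quotient of $C_A\otimes K$ by the radical of $f_A$ is a twisted
determinant. All these radicals have codimension $r^2$, so the inclusions
$C_\emptyset\subset C_A$ identify all the quotients with a single $(V,\Nm)$.
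Since $C/C_\emptyset=\bigoplus_{a\in S}C_{\{a\}}/C_\emptyset$, the maps
$C_{\{a\}}\to V$ glue to an $\F_q$-linear map
\[\iota:C\longrightarrow V,\]
and $\Nm\circ\iota$ restricts to $f_A$ for every small $A$. In a basis adapted
to this direct sum, each coefficient of $\Nm\circ\iota$ is a coefficient of
some $f_A$ with $|A|\leq r$. Let $E$ and $E_A$ be the lattices generated by
$\iota(C)$ and $\iota(C_A)$.

\smallskip
\emph{Step 2: the evaluation points.}
For a block $i$ put $A_i=\{i\}\cap S$. For a small $A\supset A_i$, let $P_A(i)$
be the set of $p\in X(\F_q)$ with $\psi_{C_A}(p)=[\det M_i|_{C_A}]$. We declare
it empty if $M_i$ is not surjective on $C_{A_i}$. These sets decrease as $A$
grows, and $|P_{A_i}(i)|$ is at most a constant $w$.

Call $i$ \emph{exceptional} if $P_A(i)$ is empty for some $A$ of size at most
$(r+1)w$. There are at most $b$ exceptional blocks. Otherwise the union of
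$b+1$ such sets $A$ would contradict Proposition~\ref{prop:fixed}(ii).

If $i$ is not exceptional, some point $p_i$ belongs to $P_A(i)$ for all
$A\supset A_i$ of size at most $r+1$. Indeed, if each point of $P_{A_i}(i)$
were excluded by such a set, the union of these sets would make $i$
exceptional. It follows that $\Nm\circ\iota$, divided by a local generator of
$\LL(E)$, reduces at $p_i$ to a nonzero multiple of $\det M_i$ on all of $C$.

So $\det M_i$ factors through the surjection from $C$ to the fibre of $E$ at
$p_i$. The kernel of this surjection lies in the radical $\ker M_i$, and equals
it for reasons of dimension. Hence $p_i$ is regular, and $M_i$ is the
evaluation at $p_i$.

Two blocks with the same point have the same kernel. By Lemma~\ref{lem:indep},
the $p_i$ become distinct once we declare at most $\Delta$ further blocks
exceptional. Since $d$ is large, $\iota$ is injective.

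\smallskip
\emph{Step 3: the degree.}
Let $G_A$ be the sum of the points $p_a$ over the non-exceptional $a\in A$. At
such a point $E_A=E$, while $E_\emptyset\subset E(-p_a)$. Therefore
\[E_A\supset E_\emptyset(G_A)\qquad\text{and}\qquad
\LL(E_A)\supset\LL(E_\emptyset)(rG_A).\]
For small $A$, Proposition~\ref{prop:fixed}(i) gives $N(E_A)\leq r|A|+O(1)$. So
the colength of the second inclusion is at most a constant $b'$.

The sheaf $\LL(E)$ is the sum of the $\LL(E_A)$ with $|A|\leq r$. If
$\LL(E_\emptyset)(rG_S)$ had colength more than $b'$ in it, this would be
visible at $b'+1$ places or fewer, hence in a single $\LL(E_A)$ with
$|A|\leq r(b'+1)$. We have just excluded that. Thus
\[N(E)\leq r|S|+O(1)\leq\kappa/r+O(1).\]
As $E$ is generated by its sections, it contains a trivial bundle of rank
$r^2$, and $h^0(E)\leq\deg E+r^2$. Lemma~\ref{lem:degree} now gives
$h^0(E)\leq\kappa+O(1)$. So $\iota(C)$ has bounded codimension in $H^0(E)$. In
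the same way, $\iota(C_A)$ has bounded codimension in $H^0(E_A)$ for small $A$.

\smallskip
\emph{Step 4: the form is anisotropic.}
Lemma~\ref{lem:small} applies, with $h=O(1)$, to a basis of $V$ taken in
$\iota(C_\emptyset)$ and starting with $\iota(c_0)$. If $\Nm$ were isotropic,
there would be a nonzero isotropic $z\in H^0(E_\emptyset(G))$ with $G$
effective of bounded degree. Then $H^0(E_A)$ would contain the space
$H^0(\OO_X(G_A-G))\,z$, of dimension at least $|A|-O(1)$. For $|A|$ a large
constant, this space would contain a nonzero word of $C_A$. That word would be
singular in all non-exceptional blocks of $T$. This contradicts \eqref{eq:cork}
for $C_A$, since $T$ is large.

So, on its non-exceptional blocks, $C$ is a subcode of bounded codimension of
the code attached to $E$ and the $p_i$. The bound on $s$ follows from the
Hasse--Weil bound, after enlarging $B$. \qed

\section{The maximal length}\label{sec:length}

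In this section we prove Theorem~\ref{thB}. The lower bound is
Proposition~\ref{prop:construction}. For the upper bound, let $C$ be a code as
in the theorem with $s>N_q(g)-2$, and let $q$ be large. Then
$s\geq q-O(\sqrt q)$, so $d$ is large and Theorem~\ref{thA} applies.

We keep the notation $X$, $V$, $E$, and identify $C$ with $\iota(C)$. Let
$P\subset X(\F_q)$ be the set of evaluation points and $e=s-|P|$ the number of
exceptional blocks. The points of $P$ split in $K'$, which has bounded genus by
Lemma~\ref{lem:small}. In the unitary case this would give
$|P|\leq q/2+O(\sqrt q)$. So $V$ is a division algebra, and $P$ misses only
$O(\sqrt q)$ rational points.

\subsection{Words with rational zeros}
For $S\subset P$, let $C(S)$ be the space of words that vanish on $S$. Fix a
large constant $\kappa_2$. A \emph{test space} is a subspace $C'$ of
codimension at most $r^2e$ in some $C(S)$ with
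\[\kappa_2\leq\dim C(S)\leq\kappa_2+2r^2.\]
With the blocks outside $S$, it is a code of bounded defect. We write $E'$ for
the lattice it generates and put $N(C')=N(E')$.

We have $N(C')\leq N(E)-r|S|\leq\frac1r\dim C'+O(1)$. As in Step~3 above, $C'$
has codimension $O(1)$ in $H^0(E')$, independently of $\kappa_2$. Moreover,
over $\overline\F_q$,
\begin{equation}\label{eq:H1}
H^1(E'(-G))=0\quad\text{for all effective $G$ with }
\deg G\leq\kappa_2/r^2-O(1).
\end{equation}
Indeed, Serre duality would otherwise give a nonzero map $E'\to\omega_X(G)$. It
vanishes on at most $2g_X+\deg G$ fibres. By Lemma~\ref{lem:indep}, we can find
$\kappa_2/r^2-O(1)$ other points of $P\setminus S$ whose blocks are independent
on $C'$. The image of $C'$ has at least that dimension, whereas
$h^0(\omega_X(G))\leq g_X+\deg G$.

From \eqref{eq:H1} and Lemma~\ref{lem:degree} we get
\begin{equation}\label{eq:dim}
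\dim C'\leq h^0(E')=\chi(E')\leq r\big(N(C')+1\big)-r^2g_X.
\end{equation}
By the \emph{zeros} of $c\in C'$ we now mean those of the section $\Nm(c)$ of
$\LL(E')$.

\begin{lemma}\label{lem:sym}
Over $\overline\F_q$, the generic word of a test space has $N(C')$ simple
zeros, and their Galois group is the full symmetric group.
\end{lemma}

\begin{proof}
Consider the linear forms on $H^0(E')$ that vanish on $C'$ and factor through
$E'|_G$ for some effective $G$ of degree at most four. They span a space of
bounded dimension, so they all factor through one $E'|_{G_0}$ with $\deg G_0$
bounded. Let $\Sigma$ be the union of the support of $G_0$ and of the finite
set of points where the form on the fibre of $E'$ is not a determinant.

Let $G_1$ be supported outside $\Sigma$ and $G_2$ inside it, both effective,
with $\deg(G_1+G_2)\leq4$. By \eqref{eq:H1}, the image of $C'$ in
$E'|_{G_1+G_2}$ is the product of $E'|_{G_1}$ and of its image in $E'|_{G_2}$.

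The generic word has no zero in $\Sigma$, by the definition of $\LL(E')$.
Outside $\Sigma$, a multiple zero at a given point is a condition of
codimension two. So the generic word has simple zeros. The variety of words
with two marked distinct zeros outside $\Sigma$ is irreducible, so the Galois
group is $2$-transitive.

Fix $p\notin\Sigma$. The words with corank one and a multiple zero at $p$ form
an irreducible variety. Let $c$ be a general one. Applying the product
decomposition to the divisors $3p$, $2p+x$ with $x\in\Sigma$, and $2p+2p'$ with
$p'\notin\Sigma\cup\{p\}$, we see that $p$ is a double zero of $c$ and that all
its other zeros are simple. The incidence variety of words and zeros is smooth
at $(c,p)$, because the corank is one. Over the henselization at $c$ it
therefore splits into trivial sheets and one irreducible double sheet. So the
Galois group contains a transposition, and the lemma follows.
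\end{proof}

\begin{lemma}\label{lem:T}
There is a set $T\subset P$ with $|T|\leq\frac23\delta s$ such that, for every
test space $C'$ and every point $x$, some word of $C'$ has $N(C')$ distinct
zeros in $T\setminus\{x\}$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\kappa_2$ and $\delta$. By
Lemma~\ref{lem:sym}, the variety of words of $C'$ with simple zeros, together
with an ordering of these zeros, is geometrically irreducible. It is defined by
boundedly many equations and inequations of bounded degree. By the Lang--Weil
estimate \cite{LW54}, a proportion at least $\varepsilon>0$ of the words have
$N(C')$ distinct rational zeros. A given point is a zero for a proportion at
most $r/q$ of the words. So we can choose greedily $\varepsilon'q$ words whose
zero sets are pairwise disjoint subsets of $P$ of size $N(C')$, for a constant
$\varepsilon'>0$.

The zero sets depend only on the morphism from $X$ to $\PP(\Sym^rC'^*)$ defined
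by $\Nm$. It has bounded degree, so, after choosing a basis of $C'$, there are
only $q^{O(1)}$ possibilities for it. Fix one family of disjoint zero sets for
each morphism that occurs. Put each point of $P$ in $T$ independently with
probability $\delta/2$. For a given family, the probability that $T$ contains
fewer than two of its members is exponentially small in $q$. So is the
probability that $|T|>\frac23\delta s$. A union bound finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thB}}
No nonzero word is supported on $T$ and the exceptional blocks, since
$d\geq\delta rs$. Adding points one at a time, we find $S\subset P\setminus T$
with $\kappa_2\leq\dim C(S)\leq\kappa_2+r^2$. Put $D_S=rs-d-r|S|$. This bounds
the total corank outside $S$ of a nonzero word of $C(S)$.

Let $C'\subset C(S)$ be a test space. Suppose that all its words have total
corank at least $j$ on a set made of exceptional blocks and of at most one
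point of $P\setminus S$. A word is singular at each of its zeros in $P$, so
Lemma~\ref{lem:T} gives
\begin{equation}\label{eq:N}
N(C')\leq D_S-j.
\end{equation}
Combining \eqref{eq:dim} and \eqref{eq:N} for $C(S)$ itself, we find
\begin{equation}\label{eq:chain}
r(D_S+1)-\Delta\leq\kappa-r^2|S|\leq\dim C(S)\leq r(D_S+1)-r^2g_X.
\end{equation}
Hence $g_X\leq g$. For fixed $g\geq1$ we have $N_q(g)=q+(2g-o(1))\sqrt q$ as
$q\to\infty$; this consequence of Katz--Sarnak theory is proved in
\cite{BHLR24}. Since $N_q(g)-2<s\leq\#X(\F_q)+e$, the Hasse--Weil bound forces
$g_X=g$. Thus $s\leq N_q(g)+e$, which is the first assertion.

\smallskip
Now assume that $\Delta=r^2g$. We must show that the exceptional blocks gain
nothing. Equality holds throughout \eqref{eq:chain}. So the lattice $E_S$
generated by $C(S)$ satisfies $C(S)=H^0(E_S)$ and $N(E_S)=D_S$, and gives
equality in \eqref{eq:chi}. By Lemma~\ref{lem:degree}, exactly two places
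ramify in $V$, and they are rational and of index $r$.

Let $M$ be an exceptional block, let $u\in\F_q^r$ be nonzero, and put
\[C_u=\{c\in C(S)\mid M(c)u=0\}.\]
This is a test space of codimension at most $r$ in $C(S)$, and
$N(C_u)\leq D_S-1$ by \eqref{eq:N}. So equality holds in \eqref{eq:dim}. In
other words $C_u$ has codimension exactly $r$, and it is the space of all
sections of the lattice $E_u$ that it generates. Moreover $E_u$ gives equality
in \eqref{eq:chi}, and
\[\LL(E_u)=\LL(E_S)(-x)\]
for a rational point $x=x(S,u)$. By \eqref{eq:chi}, no larger lattice has the
same sheaf of norms as $E_u$. In particular
\begin{equation}\label{eq:contains}
E_u\supset E_S(-x).
\end{equation}

We claim that $x\notin P$. If $x\in P\setminus S$, all words of $C_u$ are
singular at $x$. Then \eqref{eq:N} gives $N(C_u)\leq D_S-2$, which is false.
Suppose that $x\in S$. All of the above applies to $S'=S\setminus\{x\}$. By
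\eqref{eq:chain} the block at $x$ is surjective on $C(S')$, and comparing
degrees gives $E_S=E_{S'}(-x)$. Put $y=x(S',u)$. If $y=x$, then
\eqref{eq:contains} for $S'$ shows that $M(c)u=0$ on all of $C(S)$, which is
false. If $y\neq x$, the coefficients of $\Nm$ on $C_u$ vanish at $y$ as
sections of $\LL(E_S)$. Then $x(S,u)=y$, which is false too. The claim is
proved.

Next, we claim that the vectors $u$ for which $x(S,u)$ is unramified span
$\F_q^r$. At a ramified point the completion of $V$ is a division algebra. The
maximality of $E_u$ then shows that it consists of all elements of $E_S$ whose
norm vanishes at that point. So $C_u$ depends only on the point. The space
$\F_q^r$ is not a union of three proper subspaces. If the claim failed, the
vectors attached to one of the two ramified points would therefore span it. The
common space $C_u$ would then be killed by $M$, and \eqref{eq:N} would give
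$N(C_u)\leq D_S-r<D_S-1$. This proves the claim.

For each exceptional block, choose a basis of vectors $u$ with $x(S,u)$
unramified. Let $P'$ be the set of all points so obtained, and let $C'$ be the
common kernel of the exceptional blocks in $C(S)$. By \eqref{eq:contains}, $C'$
contains $H^0(E_S(-P'))$, which generates $E_S(-P')$ by \eqref{eq:H1}. With
\eqref{eq:N} we get
\[D_S-r|P'|\leq N(C')\leq D_S-re.\]
So $e\leq|P'|$. The sets $P$ and $P'$ are disjoint and avoid the two ramified
points. Hence
\[s=|P|+e\leq\#X(\F_q)-2\leq N_q(g)-2.\]
This contradicts our assumption on $s$ and completes the proof. \qed

\section{Conclusion}\label{sec:conclusion}

For square blocks of size at least two, a bounded defect forces a code of large
dimension and distance to come from a curve. The construction initiated in
\cite{BC24}, carried out with maximal orders and minimal ramification, gives
the longest codes of defect at most $r^2g$ in the range of Theorem~\ref{thB}.

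\subsection{Comparison with earlier results and methods}
Pellikaan, Shen and van Wee \cite{PSW91} showed that every linear code in the
Hamming metric comes from a curve if no bound is put on the degree of the
divisor. Such a representation says nothing about the distance. In
Theorem~\ref{thA} the genus and the excess degree are both bounded. It is
closer in spirit to Segre's theorem that ovals in odd characteristic are conics
\cite{Seg55}, with the difference that we do not assume the length to be close
to $q$.

Several of our tools have precedents. Maximal orders in division algebras were
brought into coding theory, for the Hamming metric, by Morandi and Sethuraman
\cite{MS98}. Proposition~\ref{prop:construction} combines them with the norm
argument of \cite{BC24}. Menichetti \cite{Men96} used the Lang--Weil estimate
to factor the determinant of a semifield over a large field. Our starting point
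is the same observation, made for many determinants at once.
Lemmas~\ref{lem:monodromy} and~\ref{lem:sym} adapt the uniform position
arguments of \cite{Rat87,BH86} to a nonlinear family of hyperplanes. The
leading entries in Lemma~\ref{lem:degree} follow Meshulam's method for spaces
of matrices of bounded rank \cite{Mes85}.

\subsection{Perspectives}
Our results concern bounded defect, and so they have content only over large
fields. They do not settle the regime where $q$ is fixed and the defect grows
linearly with $s$. They do suggest a question about it. For $r\geq2$ and large
$q$, is the best asymptotic gap to the Singleton bound, for linear codes of a
fixed rate, of the order of the inverse of Ihara's constant?

Two more accessible problems are to make the constants explicit and to replace
the hypothesis $d\geq\delta rs$ of Theorem~\ref{thB} by $d\geq B$. It would
also be interesting to find the analogue of Theorem~\ref{thA} for rectangular
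blocks.

\begin{thebibliography}{99}

\bibitem{AZ26} V.~Astore and F.~Zullo, \emph{On the length of maximum sum-rank
distance codes}, arXiv:2610.23633.

\bibitem{Ax68} J.~Ax, \emph{The elementary theory of finite fields}, Ann. of
Math. \textbf{88} (1968).

\bibitem{Ball12} S.~Ball, \emph{On sets of vectors of a finite vector space in
which every subset of basis size is a basis}, J. Eur. Math. Soc. \textbf{14}
(2012).

\bibitem{BH86} E.~Ballico and A.~Hefez, \emph{On the Galois group associated to
a generically \'etale morphism}, Comm. Algebra \textbf{14} (1986).

\bibitem{BBGM26} P.~Beelen, E.~Berardini, A.~Gruica and M.~Montanucci,
\emph{Explicit and asymptotically good constructions of Algebraic Geometry
codes in the sum-rank metric}, arXiv:2606.09448.

\bibitem{BC24} E.~Berardini and X.~Caruso, \emph{Algebraic Geometry codes in
the sum-rank metric}, IEEE Trans. Inform. Theory \textbf{70} (2024).

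\bibitem{BCD26} E.~Berardini, X.~Caruso and F.~Drain, \emph{Duality and
decoding of linearized Algebraic Geometry codes}, arXiv:2603.11826.

\bibitem{BHLR24} J.~Bergstr\"om, E.~W.~Howe, E.~Lorenzo Garc\'ia and
C.~Ritzenthaler, \emph{Lower bounds on the maximal number of rational points on
curves over finite fields}, Math. Proc. Cambridge Philos. Soc. \textbf{176}
(2024); arXiv:2204.08551.

\bibitem{BGR21} E.~Byrne, H.~Gluesing-Luerssen and A.~Ravagnani,
\emph{Fundamental properties of sum-rank-metric codes}, IEEE Trans. Inform.
Theory \textbf{67} (2021).

\bibitem{Cam81} P.~J.~Cameron, \emph{Finite permutation groups and finite
simple groups}, Bull. London Math. Soc. \textbf{13} (1981).

\bibitem{LW54} S.~Lang and A.~Weil, \emph{Number of points of varieties in
finite fields}, Amer. J. Math. \textbf{76} (1954).

\bibitem{MP18} U.~Mart\'inez-Pe\~nas, \emph{Skew and linearized Reed--Solomon
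codes and maximum sum rank distance codes over any division ring}, J. Algebra
\textbf{504} (2018).

\bibitem{MP26} U.~Mart\'inez-Pe\~nas, \emph{The ordered sum-rank metric and
linearized multiplicity codes: NRT meets sum-rank}, arXiv:2611.19996.

\bibitem{MSK22} U.~Mart\'inez-Pe\~nas, M.~Shehadeh and F.~R.~Kschischang,
\emph{Codes in the sum-rank metric: fundamentals and applications}, Found.
Trends Commun. Inf. Theory \textbf{19} (2022).

\bibitem{Men96} G.~Menichetti, \emph{$n$-dimensional algebras over a field with
a cyclic extension of degree $n$}, Geom. Dedicata \textbf{63} (1996).

\bibitem{Mes85} R.~Meshulam, \emph{On the maximal rank in a subspace of
matrices}, Quart. J. Math. Oxford \textbf{36} (1985).

\bibitem{MS98} P.~J.~Morandi and B.~A.~Sethuraman, \emph{Divisors on division
algebras and error correcting codes}, Comm. Algebra \textbf{26} (1998).

\bibitem{PSW91} R.~Pellikaan, B.-Z.~Shen and G.~J.~M.~van Wee, \emph{Which
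linear codes are algebraic-geometric?}, IEEE Trans. Inform. Theory \textbf{37}
(1991).

\bibitem{Rat87} J.~Rathmann, \emph{The uniform position principle for curves in
characteristic $p$}, Math. Ann. \textbf{276} (1987).

\bibitem{Rei75} I.~Reiner, \emph{Maximal Orders}, Academic Press, 1975.

\bibitem{Seg55} B.~Segre, \emph{Ovals in a finite projective plane}, Canad. J.
Math. \textbf{7} (1955).

\bibitem{Wat87} W.~C.~Waterhouse, \emph{Automorphisms of $\det(X_{ij})$: the
group scheme approach}, Adv. Math. \textbf{65} (1987).

\end{thebibliography}
\end{document}
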